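\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\C}{\mathcal C}
\newcommand{\Sf}{\mathfrak S}
\newcommand{\Rf}{\mathfrak R}
\newcommand{\Ff}{\mathfrak F}
\newcommand{\U}{\mathcal U}
\newcommand{\g}{\mathfrak g}
\newcommand{\tr}{\mathsf t}
\newcommand{\nest}{\sqsubseteq}
\newcommand{\pnest}{\sqsubset}
\newcommand{\trans}{\pitchfork}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\BigSet}{Big}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Hull}{Hull}
\DeclareMathOperator{\supp}{supp}

\title{Hierarchical hyperbolicity of groups that split over 2-ended subgroups}
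\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ split as a finite graph of finitely generated groups with 2-ended edge groups. We prove that $G$ is hierarchically hyperbolic exactly when it has no non-Euclidean Baumslag--Solitar subgroup and each vertex group has a hierarchically hyperbolic structure in which certain edge groups, the branching ones, behave like coordinate lines. This extends a theorem of Robbio and Spriano from hyperbolic to arbitrary vertex groups, and we answer both questions in their paper. It follows that some cocompactly cubulated groups are not hierarchically hyperbolic. We also show that the cofiniteness condition in the definition of a hierarchically hyperbolic group is redundant.
\end{abstract}

\tableofcontents

\section{Introduction}

A splitting of a group is useful to the extent that information can be passed between the group and its pieces. This paper determines how hierarchical hyperbolicity passes, in both directions, across splittings over 2-ended subgroups. As in \cite{RS}, a group is \emph{$P$-2-decomposable} if it is the fundamental group of a finite graph of groups whose edge groups are 2-ended and whose vertex groups have property $P$.

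A group is \emph{balanced} if $tg^mt^{-1}=g^n$, with $g$ of infinite order, forces $|m|=|n|$. The group $BS(m,n)$ is \emph{non-Euclidean} if $|m|\ne|n|$. Robbio and Spriano \cite{RS} proved that a hyperbolic-2-decomposable group is a hierarchically hyperbolic group (HHG) if and only if it is balanced. For virtually torsion-free groups they showed that this is the same as having no non-Euclidean Baumslag--Solitar subgroup. Their Question~1 concerns the removal of this torsion hypothesis. Their Question~2 asks when an HHG-2-decomposable group is an HHG.

Balance is not sufficient in that generality, as tubular groups show \cite{MP}. The missing condition is expressed by two definitions. The first concerns only the splitting. Recall that a \emph{cylinder} of the Bass--Serre tree is a maximal subtree whose edge stabilizers are pairwise commensurable \cite{GL}. Here two subgroups are commensurable if their intersection has finite index in both.

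\begin{defn}
A vertex $v$ of a cylinder $Y$ is \emph{thick} if the stabilizers of the edges of $Y$ at $v$ are not Morse in $G_v$. The cylinder, and its edge groups, are \emph{branching} if $Y$ has at least two thick vertices.
\end{defn}

The second concerns a single group $H$ with a hierarchical structure, that is, a family of projections $\pi_U$ to hyperbolic spaces $\C U$ indexed by \emph{domains} $U$ (Definition~\ref{def:structure}).

\begin{defn}\label{def:straight}
An infinite order element $g\in H$ is \emph{straight} if there is a domain $U$ such that:
\begin{enumerate}
\item[(S1)] a power of $g$ fixes $U$ and is loxodromic on $\C U$, and the projections of $\langle g\rangle$ to the other domains are uniformly bounded;
\item[(S2)] the closest point projections of $\pi_U(h\langle g\rangle)$ to $\pi_U(\langle g\rangle)$ are uniformly bounded, as $h$ ranges over the elements that do not commensurate $\langle g\rangle$.
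\end{enumerate}
A 2-ended subgroup is straight if its infinite order elements are.
\end{defn}

In an HHG, (S1) says that $\langle g\rangle$ is hierarchically quasiconvex. Condition (S2) is a form of the WWPD property of Bestvina, Bromberg and Fujiwara. The standard basis vectors of $\Z^n$ and the Dehn twists in a mapping class group are straight for the usual structures.

\begin{thm}\label{thm:main}
Let $G$ be the fundamental group of a finite graph of finitely generated groups with 2-ended edge groups. Then $G$ is an HHG if and only if both of the following hold.
\begin{enumerate}
\item $G$ contains no non-Euclidean Baumslag--Solitar group.
\item Every vertex group has an HHG structure in which all its branching edge groups are straight.
\end{enumerate}
In (1) one may ask instead that $G$ be balanced, or that it have no distorted infinite cyclic subgroup.
\end{thm}

Nothing is assumed about torsion, malnormality, containers or wedges. In particular, the vertex groups of any such splitting of an HHG are themselves HHGs. When there is no branching we obtain the following. It contains the main theorem of \cite{RS} and removes its torsion hypothesis.

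\begin{corollary}\label{cor:morse}
Suppose that the vertex groups are HHGs in which the edge groups are Morse; this holds, for instance, if the vertex groups are hyperbolic. Then $G$ is an HHG if and only if it contains no non-Euclidean Baumslag--Solitar group.
\end{corollary}

Condition (2) must allow a choice of structure, since $\Z^2$ already has one for each pair of directions. In the next case it reduces to linear algebra. A virtually $\Z^n$ group $P$ acts by conjugation on $\R^n=A\otimes\R$, where $A\cong\Z^n$ is normal of finite index. Each 2-ended subgroup of $P$ determines a line in $\R^n$, its \emph{direction}.

\begin{corollary}\label{cor:abelian}
Suppose that each vertex group is hyperbolic relative to virtually abelian subgroups of rank at least two. Then $G$ is an HHG if and only if it is balanced and, for each peripheral subgroup $P$, the space $\R^n$ is a direct sum of lines that are permuted by $P$ and include the directions of all branching edge groups in $P$. For $P$ abelian, this just says that those directions are linearly independent.
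\end{corollary}

Here a vertex of a cylinder is thick exactly when the edge group is parabolic in it.

Behrstock, Hagen and Sisto asked whether all cocompactly cubulated groups are HHGs \cite[Question~A]{BHS2}. Shepherd \cite{Sh} built cubulations with no factor system, and left open whether the following group from his paper is an HHG. Let $\Gamma$ act freely and cocompactly on a product $T_1\times T_2$ of locally finite trees. An \emph{anti-torus} is a pair $g_1,g_2\in\Gamma$ translating along intersecting lines $L_1\times\{p_2\}$ and $\{p_1\}\times L_2$, such that no nonzero powers of $g_1$ and $g_2$ commute. Examples exist by \cite{Wi}.

\begin{corollary}\label{cor:cube}
If $g_1,g_2$ is an anti-torus, then $\langle\Gamma,t\mid tg_1t^{-1}=g_1\rangle$ is the fundamental group of a compact nonpositively curved square complex, and is not an HHG.
\end{corollary}

Let us compare Theorem~\ref{thm:main} with earlier work. The combination theorems of \cite[Section~8]{BHS2} and \cite{BR} give sufficient conditions, and require the edge maps to be full hieromorphisms between structures with additional properties. Characterizations are known for particular families: tubular groups \cite{MP}, crystallographic groups \cite{PS} and free-by-cyclic groups \cite{BGGH}. The first two are the models for Corollary~\ref{cor:abelian}. Related restrictions on abelian subgroups of HHGs appear in \cite{AH}.

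\medskip
\textbf{Finding Baumslag--Solitar subgroups:}
The following answers Question~1 of \cite{RS}. It was proved by Levitt \cite[Proposition~7.5]{Le} for graphs of infinite cyclic groups, and by Button \cite[Section~9]{Bu} for torsion-free vertex groups satisfying a cohomological condition.

\begin{thm}\label{thm:BS}
Let $G$ be balanced-2-decomposable. If $b\in G$ has infinite order and $tb^mt^{-1}=b^n$ with $|m|\neq|n|$, then $\langle b,t\rangle$ contains a non-Euclidean Baumslag--Solitar group.
\end{thm}

\textbf{Removing cofiniteness:}
An HHG is required to have finitely many orbits of domains. It is not clear how to preserve this when passing to subgroups, which is one reason why structures without it are studied separately \cite{ABR,AH}. We show that the two notions define the same class of groups.

\begin{thm}\label{thm:cofinite}
A finitely generated group that acts properly and coboundedly, by automorphisms, on a hierarchically hyperbolic space is an HHG. In particular, hierarchically quasiconvex subgroups of HHGs are HHGs.
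\end{thm}

\textbf{Idea of the proofs:}
We first merge nested domains that have the same orthogonal complement, much as the maximization of \cite{ABD} does at the top level. Using a variant of the eyries of \cite{PS}, we show that the merged structure is locally finite; compare \cite{HS} for cube complexes. This gives Theorem~\ref{thm:cofinite}, and frees us from checking containers or cofiniteness afterwards.

For sufficiency, straight edge groups are turned into domains, and these are identified along each cylinder. The use of a subtree as a domain comes from \cite{BHS2,BR}, and that of quasilines in place of invariant lines from \cite{HRSS}. Cylinders with one thick vertex are treated separately, since their edge groups may be positioned arbitrarily at that vertex. For necessity, we use that a line can coarsely separate a product only if it is a factor or the product is a plane.

\subsection{Questions}
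\textbf{Other vertex groups:} Theorem~\ref{thm:main} reduces hierarchical hyperbolicity to a problem about single vertex groups. We do not solve that problem in every group.
\begin{question}
Which finite sets of elements of a mapping class group, or of a right-angled Artin group, are simultaneously straight for some HHG structure?
\end{question}
\textbf{Dropping equivariance:} Our obstruction uses the group action.
\begin{question}
Is the group of Corollary~\ref{cor:cube} a hierarchically hyperbolic space?
\end{question}

\section{Graphs of groups and balanced groups}

\subsection{Trees of spaces}\label{sec:tree}
Let $G$ be as in Theorem~\ref{thm:main}, with Bass--Serre tree $T$ and stabilizers $G_v$, $G_e$. Two cylinders share at most one vertex. The stabilizer $G_Y$ of a cylinder $Y$ is the commensurator of any of its edge groups, and acts cocompactly on $Y$.

The group $G$ acts geometrically on the usual tree of spaces $X$. This graph contains a Cayley graph $X_v$ of $G_v$ for each vertex $v$ of $T$. For each edge $e=[v,w]$, a copy $X_e$ of $G_e$ is mapped equivariantly to $X_v$ and $X_w$, and the two images of each point are joined by an edge. We view $X_e$ as a subset of either vertex space. For $x\in X_v$ we write $\bar x=v$. Seen from a vertex or a subtree, $x$ lies \emph{beyond} $e$ if $e$ separates it from $\bar x$. A path between the two sides of $e$ must meet $X_e$.

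\subsection{Balanced groups}
Fix an element $b$ of infinite order. If $a^p=b^q$ with $p,q\ne0$, the \emph{size} of $a$ is $|a|=|q/p|$. In a 2-ended group containing $b$, all sizes lie in $\frac1{q_0}\Z$ for some integer $q_0$, and only finitely many elements have a given size.

\begin{proof}[Proof of Theorem~\ref{thm:BS}]
Replacing $b$ by a power, we may assume that $m,n$ are coprime. If $|m|=1$ or $|n|=1$, then $\langle b,t\rangle$ is a quotient of some $BS(1,k)=\Z[1/k]\rtimes\Z$ with $|k|\ge2$. Every nontrivial normal subgroup of this group meets $\Z[1/k]$, so $b$ has finite order in every proper quotient, and we are done. Assume $|m|,|n|\ge2$.

Comparing translation lengths shows that $b$ fixes a vertex $v$ of $T$. A power of $b$ then fixes $[v,tv]$. Since vertex groups are balanced, $t$ fixes no vertex of this segment. So $t$ is hyperbolic, and after passing to a power, $b$ fixes an edge $e$ of its axis.

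Conjugation by $t$ multiplies sizes by $|n/m|$. Hence, for $i\geq0$, if $b^x$ fixes $t^ie$ then $n^i\mid q_0x$, and if it fixes $t^{-i}e$ then $m^i\mid q_0x$. So $b$ fixes only a bounded part of the axis, and there is $i_0$ such that $mn\mid x$ whenever $b^x$ fixes both $t^{\pm i_0}e$. For $j$ large,
\[h=(t^jbt^{-j})(t^{-j}bt^j)\]
is a product of elliptic elements with disjoint fixed sets. It is therefore hyperbolic, with an axis containing $t^{\pm i_0}e$ and $e$. It commutes with a power of $b$.

Suppose that $b^x$ fixes an end of the axis of $h$. Then infinitely many conjugates $h^{-i}b^xh^i$ lie in $G_e$, and they have the same size. So $b^x$ commutes with a power of $h$, and fixes the whole axis. Let $x_0>0$ be the least such exponent, and replace $h$ by a power commuting with $b^{x_0}$. We have $mn\mid x_0$. The element $a=b^{x_0/n}$ thus satisfies
\[tat^{-1}=b^{x_0/m},\qquad ta^mt^{-1}=a^n=b^{x_0}.\]
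The ends $\xi_+=h^{+\infty}$ and $\xi_-=t^{-1}h^{-\infty}$ have stabilizers $\langle a^n\rangle$ and $\langle a^m\rangle$ in $\langle a\rangle$. As $|m|\ne|n|$, their $\langle a\rangle$-orbits are disjoint.

Let $D_+$ be the half-tree containing $\xi_+$ cut off by $h^ke$, and let $D_-$ be the half-tree containing $\xi_-$ cut off by $t^{-1}h^{-k}e$. They are invariant under $a^n$ and $a^m$ respectively. For $k$ large, their $|n|+|m|$ translates under $\langle a\rangle$ are pairwise disjoint, and avoid a vertex $o$ fixed by $a$. The element $s=h^{2k}t$ maps the complement of $D_-$ onto $D_+$, and $sa^ms^{-1}=a^n$. By induction on $r\ge1$, a word $a^{y_0}s^{\epsilon_1}a^{y_1}\cdots s^{\epsilon_r}a^{y_r}$ that is reduced in the sense of Britton's lemma sends $o$ into $a^{y_0}D_{\epsilon_1}$. Hence $\langle a,s\rangle\cong BS(m,n)$.
\end{proof}

\section{Hierarchically hyperbolic groups}

The words \emph{close} (written $\approx$), \emph{bounded} and \emph{large} refer to constants that do not depend on the points, domains, vertices or edges under discussion. A domain $U$ is \emph{unbounded} if $\C U$ has infinite diameter. We call $\pi_U(x)$ the $U$-\emph{coordinate} of $x$, and write $d_U(x,y)$ for the distance between coordinates.

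\begin{defn}\label{def:structure}
Let $G$ act geometrically on a locally finite graph $X$. An \emph{invariant structure} consists of a constant $E$ and the following $G$-equivariant data.
\begin{itemize}
\item A set $\Sf$ of domains, with a partial order $\nest$ having a greatest element $S$, and a symmetric relation $\perp$. Comparable domains are not orthogonal, and $V\nest W\perp U$ implies $V\perp U$. Domains that are neither comparable nor orthogonal are \emph{transverse}, written $\trans$. We write $\pnest$ for proper nesting.
\item $E$-hyperbolic graphs $\C U$, and $E$-coarsely Lipschitz, $E$-coarsely surjective coarse maps $\pi_U\colon X\to\C U$.
\item Sets $\rho^V_U\subseteq\C U$ of diameter at most $E$, defined when $V\pnest U$ or $V\trans U$.
\end{itemize}
These must satisfy the following axioms.
\begin{enumerate}
\item[(H1)] Chains and pairwise orthogonal families have at most $E$ elements.
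\item[(H2)] (Consistency) If $U\trans V$, then $\min\{d_U(x,\rho^V_U),d_V(x,\rho^U_V)\}\le E$ for all $x$. If $V'\nest V$, then $\rho^{V'}_U$ and $\rho^V_U$ are $E$-close when both are defined.
\item[(H3)] (Bounded geodesic image) If $V\pnest U$ and $d_V(x,y)>E$, then geodesics from $\pi_U(x)$ to $\pi_U(y)$ pass $E$-close to $\rho^V_U$.
\item[(H4)] (Large links) For each $r$ there is $N$ such that, if $d_U(x,y)\le r$, then there are at most $N$ domains $U_i\pnest U$ such that each $V\pnest U$ with $d_V(x,y)>N$ is nested in some $U_i$.
\item[(H5)] (Partial realization) Given pairwise orthogonal $V_j$ and $p_j\in\C V_j$, some $x$ has $d_{V_j}(x,p_j)\le E$ for all $j$, and $d_U(x,\rho^{V_j}_U)\le E$ whenever this is defined.
\item[(H6)] (Uniqueness) $d(x,y)$ is bounded in terms of $\sup_Ud_U(x,y)$.
\end{enumerate}
\end{defn}

The choice of $X$ is immaterial. In this section it is a Cayley graph.

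Axiom (H4) implies the usual linear form of large links. Indeed, cut a geodesic of $\C U$ into unit steps and lift the cutting points to $X$. By (H3), if $d_V(x,y)$ is large, then $d_V$ is large on one of the boundedly many steps near $\rho^V_U$. So, by \cite[Proposition~1.11]{BHS2}, an invariant structure is an equivariant \emph{almost HHS} structure in the sense of \cite{ABD}: only the container axiom is missing.

Berlyne and Russell \cite[Appendix, Theorem~A.1]{ABD} showed that it becomes an HHS structure after canonically adding domains whose spaces are points. The new domains are indexed by certain pairs $(W,\mathcal V)$, where $\mathcal V$ is a pairwise orthogonal family nested in $W$. An \emph{HHG structure} is an invariant structure with containers and finitely many orbits of domains. Exact equivariance is no restriction \cite[Section~2.1]{DHS2}.

We may therefore use the following standard facts. The first four are from \cite[Sections~1--5]{BHS2}, and $K$ denotes a fixed large constant.
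\begin{enumerate}
\item[(T1)] If $V,V'$ are comparable or orthogonal, then $\rho^V_U\approx\rho^{V'}_U$ when both are defined. If $d_V(x,y)\geq K$ and $\rho^V_U$ is defined, then $\rho^V_U$ is close to any geodesic from $\pi_U(x)$ to $\pi_U(y)$.
\item[(T2)] The \emph{product region} $P_U$ is the set of $x$ with $d_V(x,\rho^U_V)\le E$ whenever this is defined. The quantities $d(x,P_U)$ and $\sup_Vd_V(x,\rho^U_V)$ bound each other. For all $x,y$ there is a point $x*_Uy$ whose $V$-coordinate is close to $\pi_V(x)$ if $V\nest U$, to $\pi_V(y)$ if $V\perp U$, and to $\rho^U_V$ otherwise. This makes $P_U$ quasi-isometric to a product $F_U\times E_U$ of quasigeodesic spaces. The \emph{gate} of $x$ on $P_U$ is $x*_Ux$. Applying $*_{U_1},\dots,*_{U_k}$ in turn, for pairwise orthogonal $U_i$, prescribes the coordinates below every $U_i$ and gives a point close to every $P_{U_i}$.
\item[(T3)] Any $x,y$ are joined by a \emph{hierarchy path}: a uniform quasigeodesic whose projections are uniform unparametrized quasigeodesics. Only finitely many domains satisfy $d_V(x,y)\ge K$.
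\item[(T4)] (Passing up) For each $L$ there is $N$ such that, if $N$ distinct domains $V_i\pnest U$ satisfy $d_{V_i}(x,y)\ge K$, then some $W\nest U$ properly contains one of them and has $d_W(x,y)\ge L$.
\item[(T5)] For an HHG structure and $g$ of infinite order, let $\BigSet(g)$ be the set of domains where $\langle g\rangle$ has unbounded projection. It is nonempty and pairwise orthogonal, a power of $g$ is loxodromic on each member, and all other projections of $\langle g\rangle$ are uniformly bounded. In particular, $\langle g\rangle$ is undistorted. See \cite[Section~6]{DHS1}, \cite[Theorem~3.1]{DHS2} and \cite[Section~3]{AHPZ}.
\end{enumerate}

\subsection{Reduced structures}
A family of domains is \emph{locally finite} if each ball meets $P_U$ for only finitely many of its members $U$. An invariant structure is \emph{reduced} if it is locally finite and every domain other than $S$ is unbounded and orthogonal to some domain.

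\begin{thm}\label{thm:reduced}
If $G$ has an invariant structure $\Sf$, then it has a reduced one $\Rf$, and adding containers to $\Rf$ gives an HHG structure. Moreover:
\begin{enumerate}
\item elements that are straight for $\Sf$ are straight for $\Rf$;
\item if $g$ is loxodromic on a domain of $\Sf$ that is orthogonal to no domain, then $g$ is loxodromic on the top domain of $\Rf$.
\end{enumerate}
\end{thm}

Theorem~\ref{thm:cofinite} follows, since an invariant structure restricts to a hierarchically quasiconvex subgroup \cite[Proposition~5.6]{BHS2}. We begin with two ways of finding unbounded domains.

\begin{lemma}\label{lem:escape}
Let $\mathcal W$ be an upward closed set of domains. Let $x_0,x_1,\dots$ be points with $d_W(x_0,x_m)\le d_W(x_0,x_{m'})+c$ for a constant $c$, all $W\in\mathcal W$ and all $m\le m'$. If $\sup_{W\in\mathcal W}\sup_m d_W(x_0,x_m)=\infty$, then $\sup_md_W(x_0,x_m)=\infty$ for some $W\in\mathcal W$.
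\end{lemma}
\begin{proof}
The \emph{level} of a domain is the length of a longest chain below it. Consider the highest level at which the double supremum is infinite. If no single domain works, then infinitely many domains of that level satisfy $d_W(x_0,x_m)\ge K$ for all sufficiently large $m$. By (T4), the double supremum is also infinite at a higher level, a contradiction.
\end{proof}

\begin{lemma}\label{lem:witness}
For each $L$ there is $R$ such that $d(x,y)\ge R$ implies $d_V(x,y)\ge L$ for some unbounded $V$. Hence the domains containing no unbounded domain have uniformly bounded diameter.
\end{lemma}
\begin{proof}
Otherwise there are arbitrarily long hierarchy paths from $1$ with uniformly bounded projections to all unbounded domains. They subconverge to a ray with the same property. This contradicts Lemma~\ref{lem:escape} for $\mathcal W=\Sf$, which applies by (H6). For the last claim, apply the first to $x*_Ux$ and $y*_Ux$.
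\end{proof}

For domains $W,V$, let $\U(W,V)=\{U\nest W\mid U\perp V\}$. Its \emph{eyries} are the maximal elements among its unbounded members. The next lemma adapts \cite[Theorem~5.1]{PS}.

\begin{lemma}\label{lem:eyries}
Suppose that $W$ has locally finite orbit and $V$ is unbounded. Then the eyries of $\U(W,V)$ are pairwise orthogonal and have locally finite orbits. Every member of $\U(W,V)$ of sufficiently large diameter is nested in an eyrie.
\end{lemma}
\begin{proof}
Here constants may depend on $W$ and $V$. Put $\U=\U(W,V)$ and $H=\Stab(W)\cap\Stab(V)$. Suppose that $U\in\U$, $Q\notin\U$ and $\rho^U_Q$ is defined. Then $Q$ is neither orthogonal to $W$ nor nested in $V$, so one of $\rho^W_Q$, $\rho^V_Q$ is defined. By (T1),
\begin{equation}\label{eq:outside}
\rho^U_Q\approx\pi_Q(1).
\end{equation}
Let $z$ be obtained from $1$ by prescribing coordinates below pairwise orthogonal members of $\U$, as in (T2). By \eqref{eq:outside}, $z$ coarsely agrees with $1$ outside $\U$. So it is close to $P_W$ and $P_V$, and coarsely agrees with $1$ below $V$. Fix $y$ with $d_V(1,y)$ very large. Then $y*_Vz$ is at bounded distance from $z$, and $d_V(z,y*_Vz)\ge K$. By (T3) and local finiteness, the pair $(z^{-1}W,z^{-1}V)$ takes finitely many values. So $z$ is close to $H$. We have shown:
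\begin{itemize}
\item[$(\dagger)$] any coordinates prescribed below pairwise orthogonal members of $\U$ are realized, up to bounded error, by an element of $H$.
\end{itemize}

\emph{Orthogonality.} Suppose that $U_1\trans U_2$ are eyries, and let $\mathcal O=HU_1\cup HU_2$. For $U\in\mathcal O$, let $\Sigma_U$ be the union of the sets $\rho^{U'}_U$ with $U'\in\mathcal O$ transverse to $U$. We claim that $\Sigma_U$ is unbounded. Suppose that this fails, say on $HU_1$. Take a maximal pairwise orthogonal family $Q_1,\dots,Q_k$ in $HU_1$. By $(\dagger)$, there is $h\in H$ with $\pi_{Q_i}(h)$ as far as we like from $\Sigma_{Q_i}$ for every $i$. Now $hU_1$ is equal or transverse to some $Q_i$, so one of $hU_1,hU_2$ is transverse to $Q_i$. But $h$ is close to both $P_{hU_1}$ and $P_{hU_2}$, a contradiction.

We can thus choose $V_0\trans V_1\trans V_2\trans\cdots$ in $\mathcal O$ with $\rho^{V_{i-1}}_{V_i}$ far from $\rho^{V_{i+1}}_{V_i}$ for all $i\ge1$. By (H2) and induction, if $a<i<b$ then $P_{V_a}$ and $P_{V_b}$ project close to these two sets respectively. In particular, by (H5) and maximality, the $V_i$ are pairwise transverse.

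Pick $x_i\in P_{V_i}$, and let $\mathcal W$ be the set of domains properly containing some $V_i$. For $Q\in\mathcal W$, every $\rho^{V_m}_Q$ is defined and close to $\pi_Q(x_m)$. So (T1) gives the monotonicity required in Lemma~\ref{lem:escape}, and (T4) shows that the double supremum is infinite. We obtain $Q\in\mathcal W$ in which the sets $\rho^{V_m}_Q$ have unbounded union. By \eqref{eq:outside}, $Q\in\U$, contradicting the maximality of the $V_i$.

\emph{Large domains.} The eyries $W_1,\dots,W_k$ are permuted by $H$, so $H$ is close to each $P_{W_i}$. Let $U\in\U$ be nested in no $W_i$. If some $\rho^{W_i}_U$ is defined, then $\pi_U(H)$ is bounded, and hence so is $\C U$ by $(\dagger)$. Otherwise $U$ is orthogonal to every $W_i$. It then contains no unbounded domain, and Lemma~\ref{lem:witness} bounds its diameter.

\emph{Local finiteness.} Fix $y$ with $d_{W_i}(1,y)$ very large, and let $p\in P_{W_i}$. By $(\dagger)$, some $h$ in the finite index subgroup of $H$ fixing $W_i$ coarsely agrees with $p$ below $W_i$. Then $p'=(hy)*_{W_i}p$ is at bounded distance from $p$, and $d_{W_i}(p,p')\ge K$. By (T3), only finitely many translates of $P_{W_i}$ meet a given ball.
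\end{proof}

\begin{prop}\label{prop:hat}
There is $D$ with the following property. Call a domain \emph{wide} if it is $S$ or has diameter greater than $D$. Then there is an equivariant retraction $U\mapsto\hat U$ of the set of wide domains onto a locally finite subset $\Rf$, such that:
\begin{enumerate}
\item $U\nest\hat U$, and $U'\nest U$ implies $\hat U'\nest\hat U$;
\item $U\perp V$ if and only if $\hat U\perp\hat V$;
\item each member of $\Rf\setminus\{S\}$ is unbounded and orthogonal to another member.
\end{enumerate}
\end{prop}
\begin{proof}
Fix a large $L\geq K$, and an integer $R$ given by Lemma~\ref{lem:witness}. Say that an unbounded domain $V$ is \emph{visible from} $W$ if $d_V(x,y)\ge K$ for some $x$ close to $P_W$ and some $y$ with $d(x,y)\le R$. Let $\Rf_0=\{S\}$. Let $\Rf_{j+1}$ consist of the eyries of the sets $\U(W,V)$ with $W\in\Rf_j$ and $V$ visible from $W$. By induction, using (T3) and Lemma~\ref{lem:eyries}, there are finitely many orbits of such pairs and each $\Rf_j$ is locally finite. Choose $D$ large compared with $R$, and larger than the thresholds of Lemma~\ref{lem:eyries} for all pairs with $j\le E$.

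\emph{Claim. Let $U\nest W$. If some wide $V'$ is orthogonal to $U$ but not to $W$, then so is some $V$ visible from $W$.}

Take $x_0$ close to both $P_U$ and $P_W$; the gate on $P_W$ of a point of $P_U$ will do. Take $b$ with $d_{V'}(x_0,b)\ge D/2-E$. Put $z=x_0*_Ub$ and $x=x_0*_Wz$. By (T1) and (T2), the points $x$ and $z$ coarsely agree in every domain except those orthogonal to $U$ but not to $W$. Also $\pi_{V'}(x)\approx\pi_{V'}(x_0)$ and $\pi_{V'}(z)\approx\pi_{V'}(b)$, so $d(x,z)\ge R$. Let $y$ be a point at distance $R$ from $x$ on a hierarchy path to $z$. Some unbounded $V$ has $d_V(x,y)\ge L$, so $d_V(x,z)$ is large. This proves the claim.

Let $U$ be wide, and put $W_0=S$. As long as the claim applies to $U\nest W_j$, it yields a domain $V_j$, and we let $W_{j+1}$ be the eyrie of $\U(W_j,V_j)$ containing $U$. We have $W_{j+1}\pnest W_j$, because only the former is orthogonal to $V_j$. So the process stops within $E$ steps, at a domain $\hat U\sqsupseteq U$ orthogonal to every wide domain orthogonal to $U$.

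Suppose that $Q$ is wide, is orthogonal to all the $V_j$, and has a subdomain in common with $U$. Then $Q\nest\hat U$. Indeed, if $Q\nest W_j$, then $Q$ is nested in an eyrie of $\U(W_j,V_j)$. This eyrie is not orthogonal to $W_{j+1}$, and so equals it.

Taking $Q=\hat U'$ for a wide $U'\nest U$ proves monotonicity. The case $U'=U$ shows that $\hat U$ is independent of choices, hence equivariant. Taking for $Q$ the image of $\hat U$ shows that the map is a retraction. If $U\perp V$, then $\hat U\perp V$, and so $\hat U\perp\hat V$; the converse is clear. Finally, if $\hat U\ne S$, then $\hat U$ is an eyrie and is orthogonal to $\hat V_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduced}]
The new index set is $\Rf$, with the old relations. For $W\in\Rf$, let $\Ff_W=\{U\mid\hat U=W\}$. Let $\hat\C W$ be the graph on $G$ in which $x,y$ are adjacent if $d_U(x,y)\le K_1$ for all $U\in\Ff_W$, where $K_1$ is large. Write $\hat d_W$ for its metric. The new projections are the identity of $G$.

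We use two published results. First, if $\mathfrak U$ is a downward closed set of domains of an HHS, then coning off the corresponding factors gives an HHS with the remaining domains and projections \cite[Proposition~2.4]{BHS3}. Second, an HHS is hyperbolic if any two orthogonal domains include one of uniformly bounded diameter \cite[Corollary~2.16]{BHS4}.

Apply the first to $F_W$, with $\mathfrak U$ the downward closure of the wide domains below $W$ that are not in $\Ff_W$. The remaining wide domains are those of $\Ff_W$, and no two of these are orthogonal. So the resulting space is hyperbolic. By its uniqueness axiom, it is quasi-isometric to $\hat\C W$. Since $\Rf$ has finitely many orbits, we conclude the following, with uniform constants.
\begin{itemize}
\item[$(\ast)$] $\hat\C W$ is hyperbolic. The quantities $\hat d_W(x,y)$ and $\sup_{U\in\Ff_W}d_U(x,y)$ bound each other. For $U\in\Ff_W$, the map $\pi_U$ sends geodesics of $\hat\C W$ to unparametrized quasigeodesics.
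\end{itemize}

If $W'\pnest W$ or $W'\trans W$ in $\Rf$, then $\rho^{W'}_U$ is defined for all $U\in\Ff_W$, by Proposition~\ref{prop:hat}. So $P_{W'}$ is bounded in $\hat\C W$, and we take it as the new $\rho^{W'}_W$.

Axioms (H1), (H5), (H6) and the second part of (H2) follow from $(\ast)$, (T1) and (T2). If $W\trans W'$, then every member of $\Ff_W$ is transverse to every member of $\Ff_{W'}$. So the first part of (H2) follows from the old one.

For (H3), let $W'\pnest W$ with $\hat d_{W'}(x,y)$ large, and let $p\in P_{W'}$. Some $U'\in\Ff_{W'}$ has $d_{U'}(x,y)\ge K$. For each $U\in\Ff_W$, the set $\pi_U(p)\approx\rho^{U'}_U$ is then close to a geodesic from $\pi_U(x)$ to $\pi_U(y)$. By $(\ast)$, a centre of the triangle $xyp$ in $\hat\C W$ coarsely agrees with $p$ in all these domains, so it is close to $p$.

For (H4), suppose $\hat d_W(x,y)\le r$. Consider the domains $U\nest W$ outside $\Ff_W$ with $d_U(x,y)>K+D$. The number of maximal ones is bounded in terms of $r$, since otherwise (T4) gives a member of $\Ff_W$ with too large a projection. Their images $\hat U\pnest W$ are the required domains.

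By $(\ast)$, the new product regions are close to the old ones, so $\Rf$ is reduced. If $\mathcal V$ is a pairwise orthogonal family nested in $W$, then some point is close to $P_W$ and to all $P_V$ with $V\in\mathcal V$. So there are finitely many orbits of pairs $(W,\mathcal V)$, and adding containers gives an HHG structure.

Finally, an element that is loxodromic on $\C U$ is loxodromic on $\hat\C\hat U$, which proves (2). Let $g$ be straight with domain $U$. Then (S1) holds for $\hat U$ by $(\ast)$. If $h\langle g\rangle$ has large projection to $\langle g\rangle$ in $\hat\C\hat U$, then it passes close to two distant powers of $g$. The same is then true in $\C U$, so $h$ commensurates $\langle g\rangle$. This proves (1).
\end{proof}

\subsection{Straight elements}
Note that (S2) follows from (S1) when $\C U$ is a quasiline. Indeed, if $h$ fixes $U$, then $h\langle g\rangle$ is at finite Hausdorff distance from $\langle g\rangle$ by (H6), so $h$ commensurates $\langle g\rangle$. Otherwise $\pi_U(h\langle g\rangle)$ is bounded.

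\begin{lemma}\label{lem:morse}
In a reduced structure, an infinite order element $g$ is Morse if and only if it is loxodromic on $\C S$. In that case $g$ is straight and $\Comm\langle g\rangle$ is 2-ended.
\end{lemma}
\begin{proof}
The action on $\C S$ is acylindrical \cite[Theorem~14.3]{BHS1}. So a loxodromic element is Morse \cite{Si}, has 2-ended commensurator \cite[Lemma~6.5]{DGO}, and satisfies (S2) \cite[Proposition~4.7]{BBF}. It satisfies (S1) by (T5). If instead $\BigSet(g)$ contains $U\ne S$, then $\langle g\rangle$ lies near $P_U$, an undistorted product of two unbounded spaces. So $g$ is not Morse.
\end{proof}

We now turn straight subgroups into domains. For Morse subgroups, compare \cite[Section~6]{BHS3} and \cite{ABR}.

\begin{lemma}[Adding lines]\label{lem:lines}
Let $\Sf$ be a reduced structure on $H$. Let $\mathcal L$ be a finite union of conjugacy classes of commensurability classes of straight 2-ended subgroups. Then $H$ has an invariant structure with index set $\Sf\sqcup\mathcal L$, and top domain $S$, such that:
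\begin{enumerate}
\item each $\ell\in\mathcal L$ is minimal, and a subgroup $C$ in the class $\ell$ acts coboundedly on the quasiline $\C\ell$ and has uniformly bounded projections to the other domains;
\item if $C$ is Morse, then $\ell$ is transverse to all domains other than $\ell$ and $S$;
\item for any $g$ of infinite order, a domain where $\langle g\rangle$ has large projection is nested in a member of the original set $\BigSet(g)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For orbit representatives $\ell$, let $Z_\ell=\Stab(\ell)=\Comm(C)$, and put $Z_{h\ell}=hZ_\ell$. Let $U=U(\ell)$ be the domain given by (S1). The commensurator fixes $U$ and preserves the pair of endpoints of $C$ in $\partial\C U$. So $A_\ell=\pi_U(Z_\ell)$ is a uniform quasiline.

\emph{(a) If $V\ne U$ is not orthogonal to $U$, then $\pi_V(Z_\ell)$ is bounded.} If $\rho^U_V$ is defined, this holds because $Z_\ell$ is close to $P_U$. Let $V\pnest U$. Each coset of $C$ in $\Comm(C)$ has bounded projection to $V$ by (S1). All these cosets run out to a common end of $A_\ell$, so their projections coarsely agree by (H3).

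\emph{(b) If $\ell\ne\ell'$ and $U(\ell)=U(\ell')$, then $A_{\ell'}$ has bounded projection to $A_\ell$.} Otherwise the two quasilines have a long overlap. Some loxodromic $g'$ in the class $\ell'$ translates $A_{\ell'}$ by a bounded amount, so $g'A_\ell$ has a long overlap with $A_\ell$. By (S2), $g'$ fixes $\ell$. Hence the two quasilines have the same endpoints, and $\ell=\ell'$ by (S1) and (H6).

Let $\C\ell$ be a thickening of $A_\ell$, and let $\pi_\ell$ be $\pi_U$ followed by closest point projection. In each $\C U$, cone off the quasilines $A_\ell$ with $U(\ell)=U$. The result is uniformly hyperbolic, and its geodesics are uniformly close to the images of the old ones \cite[Proposition~2.5]{KR}. Declare $\ell\pnest V$ when $U(\ell)\nest V$, and let $\ell$ have the same orthogonality relations as $U(\ell)$. Put $\rho^\ell_Q=\pi_Q(Z_\ell)$, which is bounded by (a) and (b). For an old domain $V\trans\ell$, let $\rho^V_\ell$ be the projection of $\rho^V_{U(\ell)}$ to $A_\ell$.

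Axiom (H1) is clear. Axiom (H2) is inherited, except in two cases. For two lines in the same $\C U$, it is the usual inequality for closest point projections in a hyperbolic space. For $\ell$ and $V\pnest U(\ell)$, suppose that $\pi_\ell(x)$ is far from $\rho^V_\ell$. Then a geodesic from $\pi_{U(\ell)}(x)$ to $\pi_\ell(x)$ stays far from $\rho^V_{U(\ell)}$, so $\pi_V(x)\approx\pi_V(Z_\ell)$ by (H3). This also covers $\ell$ and a line $\ell'$ with $U(\ell')=V$.

Axiom (H3) follows from the comparison of geodesics, since a geodesic with large projection to $A_\ell$ passes close to $A_\ell$. For (H5), realize a point of $A_\ell$ by a point of $Z_\ell$ and apply $*_{U(\ell)}$.

Suppose that $x,y$ are $r$-close in the coned-off $\C U$. They are joined by a sequence of $O(r)$ points, where consecutive ones are either close in the old $\C U$ or lie in a common $Z_\ell$ with $U(\ell)=U$. On a step of the first kind the old (H4) applies. On a step of the second kind, $\ell$ is the only domain properly nested in $U$ that can have large projection. This gives (H4). Moreover, the old geodesic between $\pi_U(x)$ and $\pi_U(y)$ lies in a controlled neighbourhood of $O(r)$ points and quasilines. Its length is therefore bounded in terms of $r$ and $\sup_\ell d_\ell(x,y)$, which gives (H6).

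Properties (1)--(3) follow from the construction, Lemma~\ref{lem:morse} and (T5).
\end{proof}

\section{Hierarchical hyperbolicity of the fundamental group}

In this section we prove the following combination theorem.

\begin{thm}\label{thm:sufficient}
If $G$ is balanced and satisfies condition (2) of Theorem~\ref{thm:main}, then $G$ is an HHG.
\end{thm}

By Theorem~\ref{thm:reduced}, it suffices to construct an invariant structure on the tree of spaces.

\subsection{Lines and gates}
Call a cylinder $Y$ \emph{absorbed} if it has exactly one thick vertex $w$. Then $G_Y$ fixes $w$, and $G_Y\cap G_u$ is 2-ended for every other $u\in Y$, by Lemma~\ref{lem:morse}. Replace $Y$ by the star joining $w$ to each such $u$. Doing this for all absorbed cylinders gives a cocompact $G$-tree with the same vertices and with 2-ended edge stabilizers, which we still call $T$. An edge $[w,u]$ of such a star is \emph{absorbed}, with \emph{head} $w$ and \emph{tail} $u$. A \emph{block} is either an absorbed edge or a non-absorbed cylinder. From now on in this section, $Y$ denotes a non-absorbed cylinder.

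If $v$ is an endpoint of $e$ but not its head, then $G_e$ is branching or is Morse in $G_v$. So we may apply Theorem~\ref{thm:reduced} and Lemmas~\ref{lem:morse} and~\ref{lem:lines}. We obtain, equivariantly, structures $\Sf_v$ on $X_v$ with top domain $S_v$ and a line $\ell_{v,e}$ for each such edge $e$. The line depends only on the cylinder of $e$, and we also write $\ell_{v,Y}$. Call $\ell_{v,e}$ \emph{discarded} if $v$ is the tail of $e$. Let $\Sf_v^*$ be $\Sf_v$ without $S_v$ and the discarded lines. Then:
\begin{enumerate}
\item[(V1)] $X_e$ is close to $P_{\ell_{v,e}}$, maps quasi-isometrically onto $\C\ell_{v,e}$, and has bounded projection to all other domains.
\item[(V2)] A discarded line is transverse to every other domain except $S_v$.
\item[(V3)] If $v$ is the head of $e$, then the domains where $X_e$ has large projection are nested in boundedly many members of $\Sf_v^*$. In particular, they belong to $\Sf_v^*$.
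\end{enumerate}

The next lemma is the only place where balance is used.

\begin{lemma}\label{lem:common}
There are uniform quasilines $\Lambda_Y$ and uniform quasi-isometries $\C\ell_{v,Y}\to\Lambda_Y$ for $v\in Y$, forming a $G$-equivariant family, such that for each edge $e$ of $Y$ the two induced maps $X_e\to\Lambda_Y$ are uniformly close.
\end{lemma}
\begin{proof}
It suffices to work with one $Y$ and the group $G_Y$. Measure sizes against a fixed infinite order element of an edge group. As $G$ is balanced, sizes are invariant under conjugation by $G_Y$. We may therefore rescale the spaces $\C\ell_{v,Y}$ equivariantly so that infinite order elements of edge groups have stable translation length equal to their size. For each edge $e$, choose, equivariantly, a copy $A_e$ of $\R$ with an isometric $G_e$-action having these translation lengths, and a $G_e$-equivariant map $X_e\to A_e$. Through $X_e$ we obtain $(1,c)$-quasi-isometries $A_e\to\C\ell_{v,Y}$ for $v\in e$, with $c$ uniform.

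Let $e\ne e'$ meet at $v$. Consider the isometries $A_e\to A_{e'}$ that commute with the maps to $\C\ell_{v,Y}$ up to a fixed large error. They form a nonempty bounded set, and any two differ by a translation. Let $\sigma_{e,e'}$ be the midpoint of the convex hull of this set. This choice is equivariant, and $\sigma_{e',e}=\sigma_{e,e'}^{-1}$. Define $\sigma_{e,e'}$ for arbitrary edges by composing along the geodesic between them, with $\sigma_{e,e}$ the identity.

For any three edges, $\sigma_{e',e''}\sigma_{e,e'}$ is uniformly close to $\sigma_{e,e''}$, because everything cancels exactly except at the centre of the tripod. Let $\Lambda_Y$ be the graph on $\bigsqcup_eA_e$ in which $a\in A_e$ is adjacent to $a'\in A_{e'}$ when $|\sigma_{e,e'}(a)-a'|\le1$. Each inclusion $A_e\to\Lambda_Y$ is a uniform quasi-isometry, and the lemma follows.
\end{proof}

For an absorbed edge $e$ with tail $u$, put $\Lambda_e=\C\ell_{u,e}$. Thus, for each block $B$ and each vertex $u\in B$ that is not the head of $B$, points of $X_u$ have a $\Lambda_B$-coordinate.

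We define \emph{gates} $\g_v(x)\in X_v$ by induction on $d(v,\bar x)$, starting with $\g_{\bar x}(x)=x$. Let $e$ be the first edge of $[v,\bar x]$, let $B$ be its block, and let $u$ be the last vertex of $B$ on this segment. If $v$ is the tail of $e$, let $\g_v(x)$ be any point of $X_e$; by (V1), the choice affects only the discarded coordinate $\ell_{v,e}$. Otherwise, let $\g_v(x)$ be a point of $X_e$ with coarsely the same $\Lambda_B$-coordinate as $\g_u(x)$.

Errors do not accumulate in this recursion. If $\bar x\ne u$, the next edge $e'$ lies in a different cylinder. By (V1)--(V3), it determines the $\Lambda_B$-coordinate of $\g_u(x)$ up to bounded error, unless $B$ is not absorbed and $u$ is the head of $e'$. In that case the block $e'$ is absorbed, and the dependence stops one step later. Together with Lemma~\ref{lem:common}, this shows that for $U\in\Sf_v^*\cup\{S_v\}$ the map $\pi_U\g_v$ is coarsely well defined and uniformly coarsely Lipschitz. The same holds for a discarded line $\ell_{v,e}$, on the side of $e$ containing $v$.

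\subsection{The structure}
\textbf{Domains:} Take the union of the sets $\Sf_v^*$. For each $Y$, identify all the $\ell_{v,Y}$ to one domain $\ell_Y$ with space $\Lambda_Y$, and add a domain $\tr_Y$ with $\C\tr_Y=Y$. Add a top domain $S$. The \emph{support} $\supp U$ is $Y$ for $\ell_Y$ and $\tr_Y$, and is $\{v\}$ for the other members of $\Sf_v^*$.

The graph $\C S$ is the disjoint union of the $\C S_v$, together with a vertex $c_B$ for each block, joined to $\pi_{S_v}(X_e)$ whenever $v\in e\subseteq B$. For given $B$ and $v$, this attaching set is bounded. So $\C S$ is a tree of uniformly hyperbolic graphs glued at the cut vertices $c_B$, and is hyperbolic.

\textbf{Relations:} Keep the relations within each $\Sf_v^*$. Declare $\tr_Y\perp\ell_Y$, and $V\pnest\tr_Y$ whenever $V\perp\ell_Y$ in some $\Sf_v^*$. All other pairs of distinct domains below $S$ are transverse. The lines are minimal and two cylinders share at most one vertex, so these relations are as in Definition~\ref{def:structure}. By the Helly property for subtrees, a pairwise orthogonal family below $S$ lies in one $\Sf_v^*$ or in one $\{\tr_Y,\ell_Y\}$. So (H1) holds.

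\textbf{Projections:} For $U\in\Sf_v^*$ use $\pi_U\g_v$, taking the union over all choices to get equivariance. For $U=\ell_Y$ this is coarsely independent of $v\in Y$. Let $\pi_{\tr_Y}(x)$ be the vertex of $Y$ nearest to $\bar x$, and let $\pi_S(x)=\pi_{S_{\bar x}}(x)$.

Let $R_V=\bigcup_{v\in Y}P_{\ell_{v,Y}}$ if $V$ is $\ell_Y$ or $\tr_Y$. For the other $V\in\Sf_v^*$, let $R_V=P_V\subseteq X_v$. Put $\rho^V_U=\pi_U(R_V)$.

The following observations come directly from the definitions and (V1)--(V3). In them, $U,V\ne S$.
\begin{enumerate}
\item[(O1)] If $v\in\supp V$, then $\g_v(R_V)$ is close to the product region of $V$ in $X_v$. For $V=\tr_Y$, this means that of $\ell_{v,Y}$.
\item[(O2)] Let $x,y$ lie beyond an edge $e$ leaving $\supp U$. If $d_U(x,y)$ is large, then $e$ is absorbed with its head in $\supp U$, the set $\pi_U(X_e)$ is large, and $d_{\ell_{u,e}}(\g_ux,\g_uy)$ is large, where $u$ is the tail. In this case $x,y$ do not lie beyond a common edge at $u$, so $u\in[\bar x,\bar y]$.
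\item[(O3)] If $v\in[\bar x,\bar y]$, then a geodesic of $\C S$ from $\pi_S(x)$ to $\pi_S(y)$ passes close to every point of a geodesic of $\C S_v$ between the coordinates of $\g_vx$ and $\g_vy$. It also passes through $c_B$ for every block $B$ with an edge in $[\bar x,\bar y]$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:sufficient}]
\textbf{The sets $\rho^V_U$ are bounded.} This is clear if $U$ is $S$ or $\tr_Y$. If $U\in\Sf_v^*$ and $v\in\supp V$, it follows from (O1). If the supports are disjoint, then by (O2) we need only bound the $\ell_{u,e}$-coordinate of $\g_u(R_V)$. If $u\in\supp V$, use (O1) and (V2). Otherwise, $R_V$ lies beyond a single edge at $u$ other than $e$.

\textbf{Partial realization.} A family in $\Sf_v^*$ is realized in $X_v$, by a point of all the relevant sets $R_V$. For $\{\tr_Y,\ell_Y\}$, use a point of an edge space of $Y$ at the prescribed vertex.

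\textbf{Consistency.} If $V'\nest V\ne S$, then $R_{V'}$ and $R_V$ come close to each other, which gives the second part of (H2). Now let $U\trans V$. If both lie in one $\Sf_v^*$, use (O1) and (H2) there.

Suppose that $U=\tr_Y$ and that the supports meet at $v$, so that $\rho^V_U=v$. If $\pi_U(x)\ne v$, then $x$ lies beyond an edge of $Y$ at $v$, and $\pi_V(x)\approx\rho^U_V$.

Suppose that the supports are disjoint. Let $e$ and $f$ be the first and last edges of the segment from $\supp U$ to $\supp V$. By symmetry, we may assume that $x$ lies beyond $e$ as seen from $\supp U$, and that $d_U(x,R_V)$ is large. By (O2), $e$ is absorbed with its head in $\supp U$ and tail $u$, and $\g_ux$ is far from $\g_u(R_V)$ in $\ell=\ell_{u,e}$. We show that $\pi_V(x)\approx\rho^U_V$.
\begin{itemize}
\item If $V\in\Sf_u^*$, then (H2) for $\ell\trans V$ gives $\pi_V(x)\approx\rho^\ell_V\approx\pi_V(X_e)\approx\rho^U_V$.
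\item If $V=\tr_Y$ with $u\in Y$, then $x$ is not beyond an edge of $Y$ at $u$. So $\pi_V(x)=u=\rho^U_V$.
\item If $u\notin\supp V$, then $x$ is not beyond the edge from $u$ towards $\supp V$. So both $x$ and $R_U$ lie beyond $f$ as seen from $\supp V$. By (O2), we are done unless $f$ is absorbed with tail $u$. In that case, (H2) for $\ell\trans\ell_{u,f}$ shows that $\g_ux$ and $\g_u(R_U)\subseteq X_e$ are close in $\ell_{u,f}$, and (O2) applies again.
\end{itemize}

\textbf{Bounded geodesic image.} Let $V\pnest U$ with $d_V(x,y)$ large. For $U\in\Sf_v^*$ the axiom is inherited. Let $U=\tr_Y$ and $V\in\Sf_v^*$ with $v\in Y$. By (V1), the points $x,y$ do not lie beyond a common edge of $Y$ at $v$. So $v$ lies between their projections to $Y$.

Let $U=S$. If $\supp V$ meets $[\bar x,\bar y]$, use (O3), together with (H3) in a vertex space when $V$ is not of the form $\tr_Y$. Otherwise (O2) provides an absorbed edge $e$. By (O3) and (H3) at its tail, the geodesic passes close to $c_e$. By (H3) at its head, $c_e$ is close to $\rho^V_S$, since $X_e$ has large projection to $V$.

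\textbf{Large links.} For $U\in\Sf_v^*$ the axiom is inherited, by (V2). If $d_{\tr_Y}(x,y)\le r$, then at most $r+1$ vertices $v\in Y$ contribute, by the previous step. For each of them, we claim that there are boundedly many maximal elements among the domains $V\perp\ell_{v,Y}$ with $d_V(\g_vx,\g_vy)$ large. This follows from (T4), applied to two points of $P_{\ell_{v,Y}}$ that agree in $\ell_{v,Y}$ and have the orthogonal coordinates of $\g_vx$ and $\g_vy$.

Suppose $d_S(x,y)\le r$. Then $[\bar x,\bar y]$ crosses at most $r$ blocks. At its endpoints, and at the vertices where the block changes, apply (O3) and (H4) in $\Sf_v$. In the resulting list, replace each discarded line $\ell_{v,e}$ by the domains given by (V3) at the head of $e$. Add $\tr_Y$ and $\ell_Y$ for each cylinder crossed. At any other vertex $v$ of the segment, both gates are close to some $P_{\ell_{v,Y}}$. So only $\ell_Y$ and domains nested in $\tr_Y$ have large projection there. By (O2), the list covers all domains below $S$ with large projection.

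\textbf{Uniqueness.} Suppose that all projection distances between $x$ and $y$ are at most $r$; bounds may now depend on $r$. The domains $S$ and $\tr_Y$ bound the length of $[\bar x,\bar y]$. For an edge $e=[v,w]$ of this segment, with $v$ nearer to $\bar x$, the points $\g_vy$ and $\g_wx$ of $X_e$ are close. If $e\subseteq Y$, this is because $d_{\ell_Y}(x,y)\le r$. If $e$ is absorbed, we use the free choice at the tail to make them equal.

It remains to bound $d(\g_vx,\g_vy)$ for $v$ on the segment, using (H6) in $\Sf_v$. The coordinates in $\Sf_v^*$ and $S_v$ are close, by assumption and (O3). So are those in a discarded line $\ell_{v,e}$ with $e$ on the segment, by the choice just made. Suppose that $e$ is not on the segment, and let $w$ be its head. The points $\g_wx,\g_wy\in X_e$ are close in every domain of $\Sf_w$, by assumption and (V3). Hence they are close, and so $\g_vx$ and $\g_vy$ are close in $\ell_{v,e}$.
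\end{proof}

\section{Hierarchical hyperbolicity of the vertex groups}

We return to the tree $T$ and the space $X$ of Section~\ref{sec:tree}, and prove the converse.

\begin{thm}\label{thm:necessary}
If $G$ is an HHG, then it satisfies condition (2) of Theorem~\ref{thm:main}.
\end{thm}

Fix a reduced structure on $X$. For a cylinder $Y$, let $\BigSet(Y)$ be the set $\BigSet(g)$, for $g$ of infinite order in any of its edge groups. Call $Y$ \emph{crooked} if $g$ is not straight in $G$. In that case $S\notin\BigSet(Y)$, by Lemma~\ref{lem:morse}. For an edge $e$, let $\Hull(X_e)$ be the set of points all of whose coordinates lie within a fixed large constant of the projections of $X_e$. If $G_e$ is straight in $G$, then $\Hull(X_e)$ is close to $X_e$.

\subsection{Product regions and edge spaces}

\begin{lemma}\label{lem:product}
Let $A,B$ be unbounded quasigeodesic spaces, and let $\gamma=(\alpha,\beta)\colon\Z\to A\times B$. Suppose that $\alpha$ is a quasigeodesic that is not coarsely dense in $A$, and that $\beta$ is a quasigeodesic or is bounded. Then, for every $r$, any two points sufficiently far from $\gamma$ are joined by a coarse path avoiding the $r$-neighbourhood of $\gamma$.
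\end{lemma}
\begin{proof}
Fix $a_*\in A$ far from $\alpha$. It suffices to join a point $(a,b)$ far from $\gamma$ to the slice $\{a_*\}\times B$. If $b$ is far from $\beta$, move $a$ to $a_*$. Otherwise $b$ is near some $\beta(t)$. If $\beta$ is bounded, then $a$ is far from $\alpha$, so we may first move $b$ far from $\beta$. If $\beta$ is a quasigeodesic, then $a$ is far from $\alpha(t)$, and hence from one of the two rays of $\alpha$ starting there. Move $b$ along the corresponding ray of $\beta$, until it reaches a point $\beta(t')$ with $\alpha(t')$ far from a fixed path from $a$ to $a_*$. Then follow that path.
\end{proof}

A vertex $v$ of a crooked cylinder $Y$ is \emph{shallow} if, for an edge $e$ of $Y$ at $v$ and every $U\in\BigSet(Y)$, all paths from $X_v$ to $P_U$ meet a fixed neighbourhood of $X_e$. This does not depend on $e$. There are finitely many orbits of edges, so the neighbourhoods can be taken uniform.

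\begin{prop}\label{prop:shallow}
A crooked cylinder $Y$ has at most one vertex $w$ that is not shallow. If there is one, then $\Hull(X_e)$ is close to $X_w$ for each edge $e$ of $Y$ at $w$.
\end{prop}
\begin{proof}
Let $g\in G_e$ have infinite order and fix each $U\in\BigSet(Y)$ and its own endpoints in $\partial\C U$. By (T5) and (H6), $g$ moves the points $z\in\Hull(X_e)$ a bounded distance. Thus the hull lies near finitely many cosets of the centralizer of $g$. In particular,
\begin{equation}\label{eq:hull}
\Hull(X_e)\text{ lies in a bounded neighbourhood of a $G_Y$-orbit.}
\end{equation}

For $U\in\BigSet(Y)$, both factors of $P_U$ are unbounded, and $X_e$ is at finite Hausdorff distance from a curve $(\alpha,\beta)$ in $F_U\times E_U$. Here $\alpha$ is a quasigeodesic. The curve $\beta$ is bounded if $\BigSet(Y)=\{U\}$, and is a quasigeodesic otherwise. Call a side of $e$ \emph{deep} if it contains points of $P_U$ arbitrarily far from $X_e$. At least one side is deep. If $|\BigSet(Y)|\ge2$, then the hull is close to every such $P_U$ and contains points arbitrarily far from $X_e$.

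\emph{Case 1: both sides are deep, for some $e$ and $U$.} By Lemma~\ref{lem:product}, $\alpha$ is coarsely dense, so $\C U$ is a quasiline. As $Y$ is crooked, $|\BigSet(Y)|\ge2$, and the lemma shows that $\beta$ is coarsely dense too. So $P_U$ is a quasiplane at finite Hausdorff distance from the hull. The same argument then applies to the other members of $\BigSet(Y)$.

Since $G_Y$ permutes $\BigSet(Y)$, it follows from \eqref{eq:hull} that its orbits are at finite Hausdorff distance from this quasiplane. So $G_Y$ is virtually $\Z^2$. The quasiplane is not near any vertex space, so for $v\in Y$ the group $G_Y\cap G_v$ has infinite index in $G_Y$ and is 2-ended. Hence the spaces $X_f$, for $f\subseteq Y$ at $v$, are uniformly Hausdorff close. A path from $X_v$ to $P_U$ ends close to an edge space of $Y$, and so passes close to one of these $X_f$. Thus every vertex of $Y$ is shallow.

\emph{Case 2: exactly one side is deep, for all $e$ and $U$.} This side does not depend on $U$, as one sees by considering the hull. Orient each edge of $Y$ towards its deep side. If $e$ points away from $v$, then a path from $X_v$ to $P_U$ either crosses $X_e$ or ends close to it. So $v$ is shallow.

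Two edges cannot both point away from $v$, since points deep beyond one would be deep on the wrong side of the other. Hence at most one vertex $w$ has no outgoing edge. Such a vertex is fixed by $G_Y$, and we conclude by \eqref{eq:hull}.
\end{proof}

\begin{lemma}\label{lem:isolated}
Let $v\in Y$ be shallow, let $e$ be an edge of $Y$ at $v$, and let $U\in\BigSet(Y)$.
\begin{enumerate}
\item The gate of $X_v$ on $P_U$ is close to $X_e$.
\item If $V\notin\BigSet(Y)\cup\{S\}$ and $\pi_V(X_v)$ is large, then $V\trans U$.
\end{enumerate}
\end{lemma}
\begin{proof}
A hierarchy path from $x\in X_v$ to its gate has coarsely constant coordinates below $U$ and orthogonal to $U$. It passes close to $X_e$, which is close to $P_U$. This proves (1), and by (T5) it also proves (2) when $V\nest U$ or $V\perp U$.

Suppose that $U\pnest V\ne S$, and that some $x\in X_v$ has $\pi_V(x)$ far from $\rho^U_V\approx\pi_V(X_e)$. There is an unbounded $V'\perp V$. For $y\in X$, follow a hierarchy path from $x$ to $x*_Vy$, and then one to the gate of this point on $P_U$. The first path stays far from $X_e$, because of its $V$-coordinate. Along the second, the $U$-coordinate is close to $\pi_U(x)$, and the $V'$-coordinate is close to $\pi_{V'}(y)$. The points near $X_e$ with this $U$-coordinate form a bounded set. So, for a suitable $y$, the second path also stays far from $X_e$. This contradicts shallowness.
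\end{proof}

\subsection{Restricting the structure}

\begin{proof}[Proof of Theorem~\ref{thm:necessary}]
Fix $v$. We construct an invariant structure on $X_v$.

\textbf{Domains.} An excursion of a hierarchy path outside $X_v$ starts and ends in the same $X_e$, whose projections are uniformly quasiconvex by (T5). So every $\pi_U(X_v)$ is uniformly quasiconvex. Keep $S$ and the domains where $\pi_U(X_v)$ has diameter above a large threshold, and use thickenings of these sets as their spaces. For kept domains, $\rho^V_U$ is close to $\pi_U(X_v)$ by (T1). All axioms except (H5) are inherited. For (H4), take the maximal domains below $U$ with projection distance above the threshold, whose number is bounded by (T4).

Call $\BigSet(Y)$ a \emph{cluster} if $Y$ is crooked and $v\in Y$ is shallow. Let $e$ be an edge of $Y$ at $v$. If another cylinder $Y'$ through $v$ had $U\in\BigSet(Y')\cap\BigSet(Y)$, then its edge spaces at $v$ would lie near $P_U$, and hence near $X_e$ by Lemma~\ref{lem:isolated}(1). This would force $Y'=Y$. In particular, clusters are disjoint. By Lemma~\ref{lem:isolated}(2), every kept $V\ne S$ outside a cluster is transverse to all its members.

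For $x\in X_v$, the coordinates $\pi_U(x)$ with $U\in\BigSet(Y)$ are coarsely those of a single point of $X_e$, by Lemma~\ref{lem:isolated}(1). The same is true of the sets $\rho^V_U$, for $V$ as above. Indeed, the sets $\rho^U_V$ are close to each other, and a point $x\in X_v$ far from them in $\C V$ has $\pi_U(x)\approx\rho^V_U$ for all $U\in\BigSet(Y)$.

So, over $X_v$, all members of a cluster carry the same data, up to uniform quasi-isometry. Replace the cluster by a single domain, orthogonal to nothing. Its space is the union of the $X_f$ over edges $f$ of $Y$ at $v$, which is close to $X_e$, made into a graph by joining nearby points. This is $G_v$-equivariant, and the axioms verified so far pass to the new domain from any member of the cluster.

\textbf{Partial realization.} The domain $S$ poses no problem, and a cluster domain is realized by points of $X_e$. Let $V_1,\dots,V_k$ be pairwise orthogonal kept domains of the remaining kind, with prescribed coordinates in $\pi_{V_j}(X_v)$. Starting from a point of $X_v$, use (T2) to get $z\in X$ that has these coordinates, is close to all $P_{V_j}$, and has every coordinate $\pi_Q(z)$ close to $\pi_Q(X_v)$. It suffices to show that $z$ is close to $X_v$.

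Suppose that $z$ lies beyond an edge $e$ at $v$, in the cylinder $Y$. For each $Q$, a hierarchy path from $z$ to a suitable point of $X_v$ has coarsely constant $Q$-coordinate, and it crosses $X_e$. So $z\in\Hull(X_e)$. If $Y$ is not crooked, or if $v$ is not shallow, we are done by Proposition~\ref{prop:shallow}. Otherwise $\pi_U(z)\approx\rho^{V_1}_U$ for all $U\in\BigSet(Y)$, and these are the coordinates of one point of $X_e$. All other projections of $X_e$ are bounded, so $z$ is close to that point.

\textbf{Conclusion.} Apply Theorem~\ref{thm:reduced} to this structure on $G_v$. If $v$ is shallow in a crooked cylinder, then the edge groups of that cylinder at $v$ are loxodromic on a cluster domain. They are therefore Morse in $G_v$, by Theorem~\ref{thm:reduced}(2) and Lemma~\ref{lem:morse}. As $v$ was arbitrary, Proposition~\ref{prop:shallow} shows that a crooked cylinder has at most one thick vertex.

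Thus branching edge groups are straight in $G$. The domain of such a group $G_e\le G_v$ is kept and lies in no cluster, so (S1) and (S2) pass to the structure on $X_v$. By Theorem~\ref{thm:reduced}(1), they also hold in the resulting HHG structure on $G_v$.
\end{proof}

\subsection{Characterizations of hierarchical hyperbolicity}

We can now prove the results stated in the introduction. Theorem~\ref{thm:main} is contained in the following.

\begin{thm}
Let $G$ be as in Theorem~\ref{thm:main}. If $G$ is an HHG, then it satisfies condition (2) of that theorem. If it satisfies condition (2), then the following are equivalent.
\begin{enumerate}
\item[(a)] $G$ is an HHG.
\item[(b)] $G$ has no distorted infinite cyclic subgroup.
\item[(c)] $G$ contains no non-Euclidean Baumslag--Solitar group.
\item[(d)] $G$ is balanced.
\end{enumerate}
\end{thm}
\begin{proof}
The first statement is Theorem~\ref{thm:necessary}.

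\noindent\fbox{$a\Rightarrow b$} This is part of (T5).

\noindent\fbox{$b\Rightarrow c$} If $tg^mt^{-1}=g^n$ with $|m|\ne|n|$, then $g$ has stable word length zero.

\noindent\fbox{$c\Rightarrow d$} The vertex groups are HHGs, hence balanced. Apply Theorem~\ref{thm:BS}.

\noindent\fbox{$d\Rightarrow a$} This is Theorem~\ref{thm:sufficient}.
\end{proof}

Corollary~\ref{cor:morse} is the case with no thick vertices.

\begin{proof}[Proof of Corollary~\ref{cor:abelian}]
We show that condition (2) is equivalent to the condition on lines.

Suppose that the lines exist. Then $P$ acts geometrically on $\R^n$, permuting the factors of the corresponding product decomposition. This gives an HHG structure with $n$ orthogonal lines, in which elements in their directions are straight. By \cite[Theorem~9.1]{BHS2}, these structures extend to $G_v$, with one copy for each peripheral coset and the coned-off Cayley graph on top. Parabolic elements satisfying (S1) still do so, and their domains are lines, so they remain straight. Non-parabolic edge groups are Morse, and so are straight after applying Theorem~\ref{thm:reduced}. This gives (2).

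Conversely, take a structure on $G_v$ as in (2), and a basis $a_1,\dots,a_n$ of $A\le P$. Each $a_j$ permutes $\BigSet(a_i)$. So, for $U\in\BigSet(a_i)$, it has bounded orbits in every $V$ for which $\rho^U_V$ is defined. It follows that the members $U_1,\dots,U_k$ of $\bigcup_i\BigSet(a_i)$ are pairwise orthogonal. By (T5), the projections of $A=\langle a_1\rangle\cdots\langle a_n\rangle$ to all other domains are uniformly bounded. In particular, $P$ permutes the $U_j$.

A finite index subgroup of $A$ fixes each $U_j$, and translates along a quasiline in $\C U_j$ by a homomorphism $\chi_j$ to $\R$. The map $(\chi_1,\dots,\chi_k)$ is proper by (H6). The subgroup $P$ is strongly quasiconvex \cite[Lemma~4.15]{DS}, hence hierarchically quasiconvex \cite[Theorem~6.3]{RST}. So this map has coarsely dense image, by (H5). It therefore extends to a linear isomorphism $\R^n\to\R^k$, whose coordinate axes are permuted by $P$. A straight element has exactly one nonzero coordinate.
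\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cube}]
The square complex is obtained by gluing both ends of an annulus to $\Gamma\backslash(T_1\times T_2)$ along the closed geodesic of $g_1$; see \cite[Section~3]{Sh}. The group $\Gamma$ has no Morse elements, so the edge group is branching. Suppose that the HNN extension is an HHG. By Theorems~\ref{thm:main} and~\ref{thm:reduced} and Lemma~\ref{lem:lines}, there is an invariant structure on $T_1\times T_2$ with a domain $\ell$ on which $g_1$ is loxodromic, and whose stabilizer is $C=\Comm_\Gamma\langle g_1\rangle$.

Every line $L_1\times\{q\}$ is parallel to the axis of $g_1$. So its projection to $\C\ell$ has positive asymptotic speed, independent of $q$. Hence there is $R$ such that every such line contains points $x,y$ with $d(x,y)\le R$ and $d_\ell(x,y)\ge K$. By (T3), only finitely many translates of $\ell$ have this property for pairs in a given ball. So $x$ is uniformly close to the orbit $C\cdot(p_1,p_2)$.

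Now $C$ preserves $L_1\times T_2$ and its product structure, and $\langle g_1\rangle$ acts cocompactly on $L_1\times\{p_2\}$. It follows that $C$ acts cocompactly on $L_1\times T_2$. This set contains the axis of $g_2$, so a nonzero power of $g_2$ lies in $C$. Since $\Gamma$ is balanced, the square of this power commutes with a nonzero power of $g_1$. This contradicts the definition of an anti-torus.
\end{proof}

\begin{thebibliography}{BGGH}
\bibitem[ABD]{ABD} C.~Abbott, J.~Behrstock and M.~G.~Durham, Largest acylindrical actions and stability in hierarchically hyperbolic groups, with an appendix by D.~Berlyne and J.~Russell, \emph{Trans. Amer. Math. Soc. Ser. B} 8 (2021).
\bibitem[ABR]{ABR} C.~Abbott, J.~Behrstock and J.~Russell, Relative hyperbolicity, thickness, and the hierarchically hyperbolic boundary, arXiv:2305.16906.
\bibitem[AHPZ]{AHPZ} C.~Abbott, M.~Hagen, H.~Petyt and A.~Zalloum, Uniform undistortion from barycentres, and applications to hierarchically hyperbolic groups, arXiv:2305.09742.
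\bibitem[AH]{AH} P.~Azuelos and M.~Hagen, Periodic quasiflats in hierarchically hyperbolic spaces, arXiv:2608.01513.
\bibitem[BHS1]{BHS1} J.~Behrstock, M.~Hagen and A.~Sisto, Hierarchically hyperbolic spaces I: Curve complexes for cubical groups, \emph{Geom. Topol.} 21 (2017).
\bibitem[BHS2]{BHS2} J.~Behrstock, M.~Hagen and A.~Sisto, Hierarchically hyperbolic spaces II: Combination theorems and the distance formula, \emph{Pacific J. Math.} 299 (2019).
\bibitem[BHS3]{BHS3} J.~Behrstock, M.~Hagen and A.~Sisto, Asymptotic dimension and small-cancellation for hierarchically hyperbolic spaces and groups, \emph{Proc. Lond. Math. Soc.} 114 (2017).
\bibitem[BHS4]{BHS4} J.~Behrstock, M.~Hagen and A.~Sisto, Quasiflats in hierarchically hyperbolic spaces, \emph{Duke Math. J.} 170 (2021).
\bibitem[BR]{BR} F.~Berlai and B.~Robbio, A refined combination theorem for hierarchically hyperbolic groups, \emph{Groups Geom. Dyn.} 14 (2020).
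\bibitem[BBF]{BBF} M.~Bestvina, K.~Bromberg and K.~Fujiwara, Constructing group actions on quasi-trees and applications to mapping class groups, \emph{Publ. Math. IH\'ES} 122 (2015).
\bibitem[BGGH]{BGGH} E.~Bongiovanni, P.~Ghosh, F.~G\"ultepe and M.~Hagen, Characterizing hierarchically hyperbolic free by cyclic groups, arXiv:2508.15738.
\bibitem[Bu]{Bu} J.~O.~Button, Balanced groups and graphs of groups with infinite cyclic edge groups, arXiv:1509.05688.
\bibitem[DGO]{DGO} F.~Dahmani, V.~Guirardel and D.~Osin, Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces, \emph{Mem. Amer. Math. Soc.} 245 (2017).
\bibitem[DS]{DS} C.~Dru\c{t}u and M.~Sapir, Tree-graded spaces and asymptotic cones of groups, \emph{Topology} 44 (2005).
\bibitem[DHS1]{DHS1} M.~G.~Durham, M.~Hagen and A.~Sisto, Boundaries and automorphisms of hierarchically hyperbolic spaces, \emph{Geom. Topol.} 21 (2017).
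\bibitem[DHS2]{DHS2} M.~G.~Durham, M.~Hagen and A.~Sisto, Correction to the article Boundaries and automorphisms of hierarchically hyperbolic spaces, \emph{Geom. Topol.} 24 (2020).
\bibitem[GL]{GL} V.~Guirardel and G.~Levitt, Trees of cylinders and canonical splittings, \emph{Geom. Topol.} 15 (2011).
\bibitem[HRSS]{HRSS} M.~Hagen, J.~Russell, A.~Sisto and D.~Spriano, Equivariant hierarchically hyperbolic structures for 3-manifold groups via quasimorphisms, \emph{Ann. Inst. Fourier} 75 (2025).
\bibitem[HS]{HS} M.~Hagen and T.~Susse, On hierarchical hyperbolicity of cubical groups, \emph{Israel J. Math.} 236 (2020).
\bibitem[KR]{KR} I.~Kapovich and K.~Rafi, On hyperbolicity of free splitting and free factor complexes, \emph{Groups Geom. Dyn.} 8 (2014).
\bibitem[Le]{Le} G.~Levitt, Quotients and subgroups of Baumslag--Solitar groups, \emph{J. Group Theory} 18 (2015).
\bibitem[MP]{MP} Z.~Munro and H.~Petyt, Coarse obstructions to cocompact cubulation, arXiv:2407.09275.
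\bibitem[PS]{PS} H.~Petyt and D.~Spriano, Unbounded domains in hierarchically hyperbolic groups, \emph{Groups Geom. Dyn.} 17 (2023).
\bibitem[RS]{RS} B.~Robbio and D.~Spriano, Hierarchical hyperbolicity of hyperbolic-2-decomposable groups, arXiv:2007.13383.
\bibitem[RST]{RST} J.~Russell, D.~Spriano and H.~C.~Tran, Convexity in hierarchically hyperbolic spaces, \emph{Algebr. Geom. Topol.} 23 (2023).
\bibitem[Sh]{Sh} S.~Shepherd, A cubulation with no factor system, arXiv:2208.10421.
\bibitem[Si]{Si} A.~Sisto, Quasi-convexity of hyperbolically embedded subgroups, \emph{Math. Z.} 283 (2016).
\bibitem[Wi]{Wi} D.~T.~Wise, Complete square complexes, \emph{Comment. Math. Helv.} 82 (2007).
\end{thebibliography}

\end{document}
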